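\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Discrete compactness modulo gauge and convergence of\\ lattice Yang--Mills dynamics at finite energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that gauge invariant spatial discretizations of the Yang--Mills equations in $3+1$ dimensions converge for all initial data of finite energy. The result covers the Kogut--Susskind lattice equations and their analogue with Whitney forms on unstructured tetrahedral meshes of the torus, for every compact gauge group. Modulo gauge, the convergence is strong in the energy norm and uniform on bounded time intervals. Neither smallness nor additional regularity is assumed. The proof uses a gauge in which the generalized Gaffney inequality and the discrete compactness extend to lattice gauge fields, together with a uniqueness theorem for weak solutions that requires no space-time estimates as hypotheses.
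\end{abstract}

\section{Introduction}

Let $\Omega$ be the flat three dimensional torus and $G$ a compact Lie group with Lie algebra $\g$. For a time dependent $\g$-valued $1$-form $A$ and $0$-form $\phi$, let
$$
E=\partial_tA-D_A\phi,\qquad B=\dd A+A\wedge A,
$$
where $D_A$ is the covariant exterior derivative. The Yang--Mills equations
$$
\partial_tE+[\phi,E]+D_A^*B=0,\qquad D_A^*E=0
$$
are the nonabelian form of the Maxwell equations. Their energy $\frac12(\|E\|^2+\|B\|^2)$ is gauge invariant, so it controls $A$ only after a gauge has been chosen. The Gaffney inequality
$$
\|A\|_{L^6}\le C\left(\|\dd A\|+\|\delta A\|+\|A\|\right)
$$
and the associated compact imbedding then become available \cite{Uhl}. On Minkowski space, global solutions were constructed by Eardley and Moncrief \cite{EM} for regular data and by Klainerman and Machedon \cite{KM} for data of finite energy; see also \cite{Tao,Oh}.

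Discrete differential forms inherit neither the inequality nor the compactness. He, Hu and Xu \cite{HHX} proved discrete versions of both by means of a Hodge mapping, with nonlinear problems as one motivation. For the abelian Maxwell--Klein--Gordon equation in two space dimensions, convergence of discretizations was proved by Christiansen and Scheid \cite{CS} and by Christiansen, Halvorsen and Scheid \cite{CHS}.

The standard discretization of the Yang--Mills equations is the lattice gauge theory of Wilson \cite{Wil}, in the Hamiltonian form of Kogut and Susskind \cite{KS}. Christiansen and Halvorsen \cite{CH} extended Wilson's action to simplicial meshes and proved its consistency. Finite element and polyhedral schemes that preserve the Gauss law were developed in \cite{CW,BKS,DOQ}. We are not aware of a convergence proof for any of these schemes at the level of finite energy.

There are two obstacles. The first is that the energy gives no compactness until one finds a time dependent lattice gauge with bounds independent of the mesh. The second is that compactness yields only a weak solution. The uniqueness in \cite{KM} holds in a class defined by space-time estimates, and such estimates are not available for discrete waves on an unstructured mesh.

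Here we remove both obstacles. Our main result, Theorem~\ref{thm:conv}, states that \emph{whenever the lattice initial data converge to data of finite energy, the lattice solutions converge for all time, strongly in energy and modulo gauge, to the Yang--Mills solution.} We use the gauge condition
\begin{equation}\label{gauge}
\partial_t\dv A=\mu\phi
\end{equation}
with a large constant $\mu$. It can be imposed on large lattice fields for a uniform time, and it makes the inequality of \cite{HHX} applicable. It also retains the null structure of the Coulomb gauge. This allows us to show that weak solutions are unique (Theorem~\ref{thm:uniq}), so that no dispersive estimate is needed on the mesh.

Several ideas are borrowed. The continuity argument for the gauge goes back to Uhlenbeck \cite{Uhl}, and lattice gauge fixing in other norms appears in \cite{Bal,Che}. The null structure is that of \cite{KM}. Strichartz estimates on frequency dependent time intervals come from \cite{BC,Tat}. Proving uniqueness by first improving the regularity of weak solutions is the strategy of Zhou \cite{Zhou} and of Masmoudi and Nakanishi \cite{MN}, who treated the Maxwell--Klein--Gordon and Maxwell--Dirac equations.

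Section~\ref{sec:prelim} fixes the notation and defines the schemes. Section~\ref{sec:main} derives the main results from two lemmas, which are proved in Sections~\ref{sec:gauge} and~\ref{sec:uniq}. Section~\ref{sec:appl} contains applications and Section~\ref{sec:concl} some closing remarks.

\section{Preliminaries}\label{sec:prelim}

Let $\Omega=\mathbb R^3/(2\pi\mathbb Z)^3$ and let $G$ be a closed subgroup of $U(n)$. Forms take values in $\g$ or in the $n\times n$ matrices. We use the inner product $\langle X,Y\rangle=\operatorname{Re}\tr(XY^*)$, which is invariant under $\Ad_gX=gXg^{-1}$. The $L^2$ inner product is $(\cdot,\cdot)$, and the norms of $L^2$, $H^s$ and $L^p$ are $\|\cdot\|$, $\|\cdot\|_s$ and $\|\cdot\|_{0,p}$. In mixed spaces such as $L^qH^s$ the first factor refers to time. Constants in $\lesssim$ never depend on the mesh size.

\paragraph{Solutions of finite energy}
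For $0$-forms $\psi$ and $1$-forms $w$ put $D_A\psi=\dd\psi+[A,\psi]$ and $D_Aw=\dd w+A\wedge w+w\wedge A$. A \emph{finite energy field} is a pair $(A,\phi)$ such that, on compact time intervals,
\begin{equation}\label{class}
A\in L^\infty H^1,\qquad \partial_tA\in L^\infty L^2,\qquad \phi\in L^\infty H^1 .
\end{equation}
Then $E,B\in L^\infty L^2$. The field is a \emph{solution} if, in the sense of distributions in $t$,
\begin{equation}\label{YM}
\frac{\dd}{\dd t}(E,w)=(E,[\phi,w])-(B,D_Aw),\qquad (E,D_A\psi)=0
\end{equation}
for all smooth $w$ and $\psi$. In this case $(A,E,B)$ is weakly continuous in $H^1\times L^2\times L^2$. By \emph{data} we mean a pair $(A^0,E^0)\in H^1\times L^2$ that satisfies the second equation in \eqref{YM}, the Gauss law. We write $\EE=\frac12(\|E\|^2+\|B\|^2)$.

A gauge transformation is a $G$-valued function $g\in L^\infty H^2$ with $\partial_tg\in L^\infty H^1$. It acts by
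$$
g\cdot A=\Ad_gA-\dd g\,g^{-1},\qquad g\cdot\phi=\Ad_g\phi-\partial_tg\,g^{-1},
$$
and it conjugates $E$ and $B$. It maps solutions to solutions, because the space-time form of \eqref{YM} extends by density to test forms with the regularity \eqref{class}. The relation $(A',\phi')=g\cdot(A,\phi)$ is equivalent to
\begin{equation}\label{gODE}
\dd g=gA-A'g,\qquad \partial_tg=g\phi-\phi'g .
\end{equation}
Hence a $G$-valued solution of \eqref{gODE} is a gauge transformation, and its norms are bounded in terms of those of the two fields.

Since $\|[A,\psi]\|\lesssim\|A\|_{0,6}\|\psi\|^{1/2}\|\psi\|_1^{1/2}$, there is a constant $c_0$ such that
\begin{equation}\label{coerc}
(D_A\psi,\dd\psi)+\mu\|\psi\|^2\ge\tfrac12\|\psi\|_1^2\qquad\text{if }\mu\ge1+c_0\|A\|_{0,6}^4 .
\end{equation}

\begin{lemma}[initial gauge]\label{lem:init}
For every $A\in H^1$ there is $g\in H^2(\Omega;G)$ such that $\dv(g\cdot A)\in H^1$ and $\|g\cdot A\|_1$ is bounded in terms of an upper bound for $\|B\|$.
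\end{lemma}
\begin{proof}
By Uhlenbeck's theorem \cite{Uhl}, a sequence of $H^1$ connections with curvatures bounded in $L^2$ has a subsequence that converges weakly in $H^1$ after $H^2$ gauge transformations. We may therefore assume that $A$ satisfies the bound. The map $\psi\mapsto\dv(e^\psi\cdot A)+\mu\psi$ is smooth from $H^2$ to $L^2$. Its derivative $\mu-\dv D_A$ at $0$ is a compact perturbation of $\mu-\Delta$, and it is injective for large $\mu$ by \eqref{coerc}. For smooth $f$ close to $\dv A$, the inverse function theorem gives a small $\psi\in H^2$ with $\dv(e^\psi\cdot A)=f-\mu\psi$.
\end{proof}

\paragraph{Discrete differential forms}
We consider a sequence of shape regular, quasi-uniform meshes of $\Omega$ with $h\to0$. The cells $K$ are either all tetrahedra or all cubes. Let $V_h^k$ be the lowest order space of discrete $k$-forms, and $I_h$ the canonical interpolation. We identify $a\in V_h^k$ with the cochain $a_\sigma=\int_\sigma a$. By scaling,
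\begin{equation}\label{scal}
\|a\|_{0,p}^p\approx h^{3-kp}\sum_\sigma|a_\sigma|^p .
\end{equation}
Estimates for products of cochains will follow from \eqref{scal} and H\"older's inequality. There are projections $\Pi_h$ onto $V_h^k$ that commute with $\dd$, are uniformly bounded in $L^2$, and satisfy $\|v-\Pi_hv\|\lesssim h\|v\|_1$ \cite{AFW,CMO}. Let $\dd_h^*:V_h^1\to V_h^0$ be the $L^2$ adjoint of $\dd$, and
$$
\|A\|_{Z}:=\|A\|+\|\dd A\|+\|\dd_h^*A\|,\qquad A\in V_h^1 .
$$
The next lemma is the periodic case of the results of \cite{HHX}. We include the short proof.

\begin{lemma}[Gaffney inequality and discrete compactness]\label{lem:HHX}
We have $\|A\|_{0,6}\lesssim\|A\|_Z$ on $V_h^1$. A sequence $A_h\in V_h^1$ with $\|A_h\|_Z$ bounded is precompact in $L^p$ for $p<6$, and its limits satisfy $\|A\|_1\lesssim\sup\|A_h\|_Z$. Moreover $\|\Pi_hv\|_Z\lesssim\|v\|_1$.
\end{lemma}
\begin{proof}
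Let $v$ have the same mean as $A$, with $\dd v=\dd A$ and $\delta v=\dd_h^*A$. Then $\|v\|_1\lesssim\|A\|_Z$ and $A-v=\dd\chi$ for some $\chi\in H^1$. As $\dd\chi\perp\dd V_h^0$,
$$
\|A-v\|\le\|\dd(\chi-\Pi_h\chi)\|=\|v-\Pi_hv\|\lesssim h\|A\|_Z .
$$
With $\bar v$ the cellwise mean of $v$, an inverse estimate gives $\|A\|_{0,6}\lesssim h^{-1}\|A-\bar v\|+\|\bar v\|_{0,6}\lesssim\|A\|_Z$. Compactness follows from Rellich's theorem. For the last claim, use $(\Pi_hv,\dd\psi)=(\delta v,\psi)+(\Pi_hv-v,\dd\psi)$ and an inverse estimate.
\end{proof}

\paragraph{Lattice gauge fields}
Give each edge and each face $\sigma$ an orientation and a vertex $o(\sigma)$. For an edge $e=(x,y)$ take $o(e)=x$. A \emph{lattice field} $U$ assigns $U_e\in G$ to each edge, and $U_e^{-1}$ to the reversed edge. Let $U_f$ be the product of these elements around the face $f$, starting at $o(f)$. Define cochains
$$
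(B_U)_f=U_f-1,\qquad (D_U\psi)_e=\Ad_{U_e}\psi_y-\psi_x\quad(\psi\in V_h^0).
$$
A \emph{lattice path} is a pair $(U(t),\phi(t))$, with $U$ Lipschitz and $\phi(t)\in V_h^0$ bounded and measurable in $t$. Its electric field is the $1$-cochain
$$
E_e=\partial_tU_e\,U_e^{-1}-(D_U\phi)_e .
$$
A lattice gauge transformation assigns $g_x(t)\in G$ to each vertex. It acts by $U_e\mapsto g_xU_eg_y^{-1}$ and $\phi_x\mapsto\Ad_{g_x}\phi_x-\partial_tg_x\,g_x^{-1}$. It conjugates $E_\sigma$ and $(B_U)_\sigma$ by $g_{o(\sigma)}$.

On each cell $K$, and for $k=1,2$, let $m^K$ be a symmetric bilinear form on the local space of discrete $k$-forms such that
\begin{equation}\label{mass}
m^K(a,a)\approx\|a\|^2_{L^2(K)},\qquad m^K(a,c)=(a,c)_{L^2(K)}\quad\text{for constant forms }c .
\end{equation}
Examples are the $L^2(K)$ product itself and, on cubes, the trapezoidal rule. Let $m^K_{\sigma\sigma'}$ be the scalar matrix of this form. Fix a vertex of $K$ and join it to each $o(\sigma)$ by a simple path of edges of $K$. Let $W_{K\sigma}$ be the product of $U$ along this path, and set
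$$
(a,b)_U=\sum_K\sum_{\sigma,\sigma'\subset K}m^K_{\sigma\sigma'}\langle\Ad_{W_{K\sigma}}a_\sigma,\Ad_{W_{K\sigma'}}b_{\sigma'}\rangle .
$$
This product is gauge invariant. By \eqref{scal}, $\|a\|_U\approx\|a\|$ uniformly in $U$.

\emph{The scheme} is the Euler--Lagrange equation for $U$ of the gauge invariant Lagrangian
\begin{equation}\label{scheme}
L=\tfrac12\|E\|_U^2-\tfrac12\|B_U\|_U^2,
\end{equation}
taken in the temporal gauge $\phi=0$. This is a mechanical system on a compact manifold. It has a unique global solution for each initial \emph{state} $(U,E)$. It conserves the energy $\EE_h=\frac12(\|E\|_U^2+\|B_U\|_U^2)$. By Noether's theorem it also conserves $(E,D_U\psi)_U$ for each fixed $\psi\in V_h^0$.

For $A\in V_h^1$ we write $U=\exp A$ if $U_e=\exp A_e$ for all $e$. We put
$$
\kappa=\max_e|A_e|\lesssim h^{1-3/p}\|A\|_{0,p},
$$
and always assume that $\kappa$ is below a small constant $\kappa_0$. For a path of this form,
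\begin{equation}\label{EA}
E=J(A)\partial_tA-D_U\phi,\qquad J(X)=\int_0^1e^{\theta\ad X}\,\dd\theta=1+O(|X|),
\end{equation}
where $J$ acts edge by edge.

\begin{lemma}[consistency]\label{lem:cons}
Let $U=\exp A$.
\begin{enumerate}
\item[(i)] $\|B_U-\dd A\|\lesssim\|A\|_{0,4}^2$. If $A_h\to A$ in $L^4$, then $B_{\exp A_h}-\dd A_h\to A\wedge A$ in $L^2$. For smooth $w$, the derivative of $B_{\exp A_h}$ with respect to $A_h$ in the direction $I_hw$ then tends to $D_Aw$ in $L^2$.
\item[(ii)] $\|D_U\psi-\dd\psi-[A,\psi]\|\lesssim\kappa\,(\|\dd\psi\|+\|A\|_{0,4}\|\psi\|_{0,4})$ for $\psi\in V_h^0$.
\item[(iii)] $|(a,b)_U-(a,v)|\lesssim\|a\|\,(\|b-v\|+h\|v\|_1+\kappa\|b\|)$ for $a,b\in V_h^k$ and $v\in H^1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $A_1,A_2,\dots$ be the values of $A$ on the successive oriented edges of $f$. Then
$$
U_f-1=(\dd A)_f+Q(A)_f+O(\max|A_i|^3),\qquad Q(A)_f=\tfrac12\Big(\sum_iA_i\Big)^2+\tfrac12\sum_{i<j}[A_i,A_j].
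$$
The remainder has $L^2$ norm $\lesssim\kappa\|A\|_{0,4}^2$, and the expansion may be differentiated. The quadratic map $Q$ is bounded from $L^4$ to $L^2$ cell by cell. If $A$ is constant on a cell, then $\sum A_i=0$. In that case $Q(A)_f$ equals $\frac12[A_1,A_2]$ on a triangle and $[A_1,A_2]$ on a square, so $Q(A)=A\wedge A$. The claims follow by comparing $A_h$ and $I_hw$ with the cellwise means of $A$ and $w$.

(ii) We have $(D_U\psi)_e=(\dd\psi)_e+[A_e,\psi_y]+O(|A_e|^2|\psi_y|)$. Replacing $\psi_y$ by the function $\psi$ on each cell costs $O(\kappa\|\dd\psi\|)$.

(iii) Replace $W_{K\sigma}=1+O(\kappa)$ by $1$. Then replace $b$ by the cellwise mean of $v$ and use \eqref{mass}.
\end{proof}

Suppose that $\kappa\to0$, $a_h\wto a$ and $b_h\to b$ in $L^2$. By (iii) and density,
\begin{equation}\label{pair}
(a_h,b_h)_{U_h}\to(a,b),\qquad \|a_h\|_{U_h}^2=\|a\|^2+\|a_h-\Pi_ha\|_{U_h}^2+o(1).
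\end{equation}

We compare a lattice state with data by
$$
\dist\big((U_h,E_h),(A,E)\big)=\inf\big\{\|A_h-A\|_{0,4}+\|g\cdot E_h-E\|+\|B_{g\cdot U_h}-B\|\big\}.
$$
The infimum is over all lattice gauge transformations $g$ and all $A_h\in V_h^1$ with $g\cdot U_h=\exp A_h$. If this distance tends to zero, we say that the states \emph{converge modulo gauge}. Their energies then converge, by \eqref{pair}.

\begin{lemma}\label{lem:cov}
The states $(\exp\Pi_hA,\Pi_hE)$ converge to $(A,E)$ modulo gauge. States that converge to $(A,E)$ modulo gauge also converge to $(g\cdot A,\Ad_gE)$ modulo gauge, for every $g\in H^2(\Omega;G)$.
\end{lemma}
\begin{proof}
The first claim follows from Lemmas~\ref{lem:HHX} and~\ref{lem:cons}(i). For the second, let $g_x=g(x)$. As $g\in W^{1,6}$, it is uniformly continuous and $\dd I_hg\to\dd g$ in $L^4$. If $A_h\to A$ in $L^4$, then the cochain
$$
\log\big(g_xe^{A_{h,e}}g_y^{-1}\big)=\Ad_{g_x}A_{h,e}-(g_y-g_x)g_x^{-1}+O\big(|A_{h,e}|^2+|g_y-g_x|^2\big)
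$$
tends to $g\cdot A$ in $L^4$. The other two cochains are conjugated by nodal values of $g$.
\end{proof}

\section{Main results}\label{sec:main}

Our results rest on two lemmas. The first provides a gauge in which the curvature controls the potential.

\begin{lemma}[Gaffney inequality modulo gauge]\label{lem:gauge}
For every $M$ there are positive constants $M_1,\ell,h_0,C_M$ and $\mu\ge1+c_0M_1^4$ with the following property. Let $h\le h_0$, and consider a lattice path on $[0,T]$ with
$$
U(0)=\exp A(0),\qquad\|A(0)\|_Z\le M,\qquad\|B_U\|_U\le M,\qquad\int_0^T\|E\|_U\,\dd t\le\ell .
$$
After a lattice gauge transformation with $g(0)=1$, the path has the form $(\exp A,\phi)$, where
\begin{equation}\label{gbounds}
\dd_h^*\partial_tA+\mu\phi=0,\qquad\|A\|_{0,6}+\|A\|_Z\le M_1,\qquad\|\partial_tA\|+\|\phi\|_1\le C_M\|E\|_U .
\end{equation}
\end{lemma}

\begin{lemma}[uniqueness in the fixed gauge]\label{lem:uniq}
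Consider two finite energy solutions on $[0,T]$ with the same data, and assume $\dv A^0\in H^1$. If both satisfy \eqref{gauge} with the same $\mu$, and $\mu\ge1+c_0\sup_t\|A\|_{0,6}^4$ for both, then they coincide.
\end{lemma}

The proofs are given in Sections~\ref{sec:gauge} and~\ref{sec:uniq}. We first derive the three theorems. From now on $B_h=B_{U_h}$.

\begin{theorem}[discrete compactness modulo gauge]\label{thm:comp}
Given $M$, take the constants of Lemma~\ref{lem:gauge} and let $T\le\ell/M$. Consider lattice paths on $[0,T]$ with $U_h(0)=\exp A_h(0)$ and
$$
\|A_h(0)\|_Z\le M,\qquad\|E_h\|_{U_h}\le M,\qquad\|B_h\|_{U_h}\le M .
$$
In the gauge of Lemma~\ref{lem:gauge}, a subsequence converges to a finite energy field $(A,\phi)$ in the following sense:
\begin{itemize}
\item $A_h\to A$ in $C([0,T];L^p)$ for all $p<6$;
\item $\phi_h\to\phi$ weakly$^*$ in $L^\infty H^1$, and $E_h\to E$ weakly$^*$ in $L^\infty L^2$;
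\item $B_h(t_h)\wto B(t)$ in $L^2$ whenever $t_h\to t$.
\end{itemize}
The limit satisfies \eqref{gauge} and $\|A\|_{0,6}\le M_1$.
\end{theorem}
\begin{proof}
By \eqref{gbounds}, Lemma~\ref{lem:HHX} and the Arzel\`a--Ascoli theorem, a subsequence of $A_h$ converges as stated. We may also assume that $\partial_tA_h$ and $\phi_h$ converge weakly$^*$. The limit satisfies \eqref{class}.

Since $\kappa\lesssim h^{1/2}$, formula \eqref{EA} and Lemma~\ref{lem:cons}(ii) give
$$
E_h-\big(\partial_tA_h-\dd\phi_h-[A_h,\phi_h]\big)\to0\quad\text{in }L^\infty L^2 .
$$
This identifies the limit of $E_h$. The limit of $B_h$ follows from Lemma~\ref{lem:cons}(i). Finally, testing the first identity in \eqref{gbounds} with $\Pi_h\psi$ gives $(\partial_tA,\dd\psi)+\mu(\phi,\psi)=0$ in the limit, which is \eqref{gauge}.
\end{proof}

\begin{theorem}[uniqueness of weak solutions]\label{thm:uniq}
Two finite energy solutions with the same data are related by a gauge transformation with $g(0)=1$.
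\end{theorem}
\begin{proof}
We first show that any finite energy field $(A,\phi)$ can be brought into the gauge \eqref{gauge} for a short time. By Lemmas~\ref{lem:HHX} and~\ref{lem:cons}, the paths $(\exp\Pi_hA,\Pi_h\phi)$ satisfy the hypotheses of Theorem~\ref{thm:comp}, with $M$ depending only on the norms in \eqref{class}. Let $g_h$ be the resulting gauge transformations, regarded as matrix valued elements of $V_h^0$. Let $(A',\phi')$ be the limit of the transformed paths. Omitting the index $h$, we have on the lattice
$$
g_y-g_x=g_xA_e-A'_eg_y+O(|A_e|^2+|A_e'|^2),\qquad\partial_tg_x=g_x\phi_x-\phi_x'g_x .
$$
So $g_h$ is bounded in $L^\infty W^{1,6}$ and $\partial_tg_h$ is bounded in $L^\infty L^6$. A subsequence converges uniformly to a $G$-valued $g$ with $g(0)=1$, and $g$ satisfies \eqref{gODE}. Thus $(A',\phi')=g\cdot(A,\phi)$.

Now take two solutions with the same data. By Lemma~\ref{lem:init}, we may apply one time independent transformation to both so that $\dv A^0\in H^1$. Choose a common $M$, hence a common $\mu$, and bring both into the gauge \eqref{gauge}. They then coincide on a short interval, by Lemma~\ref{lem:uniq}.

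The length of this interval depends only on the norms \eqref{class} of the original solutions, because \eqref{gODE} bounds the time independent transformations involved. Finitely many such steps therefore cover any compact interval. Negative times follow by time reversal.
\end{proof}

\begin{theorem}[convergence]\label{thm:conv}
Let $(A^0,E^0)$ be any data.
\begin{enumerate}
\item[(a)] There is a finite energy solution on $\mathbb R$ with these data. For every such solution, $\EE$ is constant and $(A,E,B)$ is continuous in $L^4\times L^2\times L^2$.
\item[(b)] Let $U_h$ be solutions of the scheme \eqref{scheme} whose initial states converge to $(A^0,E^0)$ modulo gauge. Then, for every $T_0<\infty$,
$$
\sup_{|t|\le T_0}\dist\big((U_h(t),E_h(t)),(A(t),E(t))\big)\longrightarrow0\qquad\text{as }h\to0 .
$$
\end{enumerate}
\end{theorem}

Initial states as in (b) exist by Lemma~\ref{lem:cov}. They need not satisfy the discrete Gauss law. The existence in (a) is the periodic counterpart of the theorem of \cite{KM}, and we obtain it as a by-product.

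\begin{proof}
Steps 1--3 prove the following local statement.

\smallskip
(L) \emph{For each $\EE_0$ there is $T>0$ with this property. Suppose the initial states converge modulo gauge to data of energy at most $\EE_0$. Then there is a finite energy solution on $[0,T]$ with gauge equivalent data such that, along a subsequence and in suitable lattice gauges, $U_h=\exp A_h$ and}
\begin{equation}\label{wconv}
A_h(t_h)\to A(t)\text{ in }L^4,\qquad E_h(t_h)\wto E(t),\qquad B_h(t_h)\wto B(t)\qquad\text{whenever }t_h\to t .
\end{equation}

\emph{Step 1: the initial gauge.}
In this step ``bounded'' means bounded in terms of $\EE_0$ for small $h$. By Lemmas~\ref{lem:init} and~\ref{lem:cov} we may assume that $\|A^0\|_1$ is bounded, that $U_h(0)=\exp A_h^0$ with $A_h^0\to A^0$ in $L^4$, and that $E_h(0)\to E^0$ in $L^2$. By Lemma~\ref{lem:cons}(i), $\|\dd A_h^0\|$ is bounded. There is no bound for $\dd_h^*A_h^0$ yet.

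To obtain one, consider the auxiliary path
$$
\exp\big((1-\theta)\Pi_hA^0+\theta A_h^0\big),\qquad\phi=0,\qquad0\le\theta\le1 .
$$
Its curvature is bounded, and so is $\|\Pi_hA^0\|_Z$. The integral of the norm of its electric field is $\lesssim\|A_h^0-\Pi_hA^0\|\to0$. Apply Lemma~\ref{lem:gauge}, and let $g_h$ be the transformation at $\theta=1$. Then $g_h\cdot U_h(0)=\exp\hat A_h$, where $\|\hat A_h\|_Z$ is bounded and $\|\hat A_h-\Pi_hA^0\|\to0$.

The transformation solves $\partial_\theta g=-\phi g$, with $\phi$ as in \eqref{gbounds}, so $\|g_h-1\|\to0$. As $g_h$ is uniformly bounded and $|E_h(0)|^2$ is equi-integrable, $g_h\cdot E_h(0)\to E^0$ in $L^2$. We may therefore assume that $\|A_h^0\|_Z$ is bounded.

\emph{Step 2: the evolution equation.}
Since $\EE_h$ is conserved, Theorem~\ref{thm:comp} applies on an interval $[0,T]$ that depends only on $\EE_0$. We work in its gauge and along its subsequence. The Euler--Lagrange equation remains valid after this time dependent change of variables, and we use the $A_{h,e}$ as coordinates.

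Fix a smooth $w$, let $w_h=I_hw$, and let a prime denote the derivative with respect to $A_h$ in the direction $w_h$. By \eqref{EA},
\begin{equation}\label{EL}
\frac{\dd}{\dd t}\big(E_h,J(A_h)w_h\big)_{U_h}=(E_h,E_h')_{U_h}-(B_h,B_h')_{U_h}+O(h\,\EE_h).
\end{equation}
The last term accounts for $W_{K\sigma}'=O(h)$. Again by \eqref{EA},
$$
E'_{h,e}=[\phi_{h,y},w_{h,e}]+O\big(|w_{h,e}|\,|\partial_tA_{h,e}|+|w_{h,e}|\,|A_{h,e}|\,|\phi_{h,y}|\big).
$$
Hence $E_h'-[\phi_h,w]\to0$ in $L^\infty L^2$. By Lemma~\ref{lem:cons}(i), $B_h'\to D_Aw$ in $L^\infty L^2$. In particular the right side of \eqref{EL} is bounded. Lemma~\ref{lem:cons}(iii) gives, uniformly in $t$,
$$
(E_h,J(A_h)w_h)_{U_h}=(E_h,w)+o(1),\qquad(E_h,E_h')_{U_h}=(E_h,[\phi_h,w])+o(1).
$$
Thus $(E_h(t),w)$ is Lipschitz in $t$, uniformly in $h$, up to an error $o(1)$. Since $E_h$ is bounded in $L^\infty L^2$, it follows that $E_h\to E$ in $C([0,T];H^{-1})$. This proves \eqref{wconv} and $E(0)=E^0$.

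As $[\phi_h,w]$ converges weakly$^*$ in $L^\infty H^1$, we can pass to the limit in $(E_h,[\phi_h,w])$. The term with $B_h$ converges by \eqref{pair}. This gives the first equation in \eqref{YM}.

\emph{Step 3: the Gauss law.}
Fix $t_1\in[0,T]$ and a smooth $\psi$. Let $(\check U,\check E)$ be the lattice solution in the temporal gauge, so that $U_h=g_h\cdot\check U$ with $g_h(0)=1$. Put $\psi_h=\Ad_{g_h(t_1)^{-1}}I_h\psi$ at each vertex. The conservation law and gauge invariance give
\begin{equation}\label{noether}
\big(E_h(t_1),D_{U_h(t_1)}I_h\psi\big)_{U_h(t_1)}=\big(E_h(0),D_{U_h(0)}\psi_h\big)_{U_h(0)} .
\end{equation}
The left side tends to $(E(t_1),D_{A(t_1)}\psi)$, by Lemma~\ref{lem:cons}(ii) and \eqref{pair}.

The functions $\psi_h$ are bounded in $L^\infty$, and $\partial_t(D_{\check U}\psi_h)_e=[\check E_e,\Ad_{\check U_e}\psi_{h,y}]$. So $\|D_{\check U}\psi_h\|$, which is bounded at time $t_1$, is also bounded at time $0$. Hence $\psi_h$ is bounded in $H^1$. For a weak limit $\psi^0$ we have $D_{U_h(0)}\psi_h\wto D_{A^0}\psi^0$. Since $E_h(0)\to E^0$ strongly, the right side of \eqref{noether} tends to $(E^0,D_{A^0}\psi^0)=0$ along a subsequence. This proves (L).

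\emph{Step 4: proof of (a).}
By \eqref{pair} and the conservation of $\EE_h$, the solution in (L) satisfies $\EE(t)\le\EE(0)$. Using the states of Lemma~\ref{lem:cov}, we can therefore restart with the same $T$ indefinitely, in both time directions. Matching the pieces by time independent gauge transformations gives a global solution.

Now take any finite energy solution and any time $t_0$. By Theorem~\ref{thm:uniq}, near $t_0$ it is gauge equivalent to the solutions that (L) produces forward and backward from its data at $t_0$. So $\EE(t)\le\EE(t_0)$ for $|t-t_0|\le T$, where $T$ is uniform on compact intervals. Exchanging $t$ and $t_0$ shows that $\EE$ is constant. Weak continuity of $(E,B)$ then implies strong continuity. The continuity of $A$ in $L^4$ follows from \eqref{class}.

\emph{Step 5: proof of (b).}
It suffices to treat $[0,T]$, since we can then restart at $T$ and reverse time. Suppose the distance stays away from zero at times $t_h\to t$, along a subsequence. Apply (L) to this subsequence. By (a),
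$$
\EE_h(t_h)=\EE_h(0)\to\EE(0)=\EE(t).
$$
By \eqref{pair}, the convergence in \eqref{wconv} is therefore strong. By Theorem~\ref{thm:uniq} and Lemma~\ref{lem:cov}, the states at $t_h$ converge modulo gauge to the data at time $t$ of the given solution. That solution is continuous by (a), so we have a contradiction.
\end{proof}

\section{Gauge fixing}\label{sec:gauge}

We now prove Lemma~\ref{lem:gauge}. Solving $\partial_tg=g\phi$ at each vertex, we may assume that the given path $\check U$ is in the temporal gauge. Let $\check E$ be its electric field.

\paragraph{A nonlinear Gaffney inequality}
By Lemmas~\ref{lem:HHX} and~\ref{lem:cons}(i), if $U=\exp A$ and $\kappa\le\kappa_0$, then
\begin{equation}\label{NG}
\|A\|_{0,6}+\|A\|_Z\le C_1\big(\|B_U\|_U+\|\dd_h^*A\|+\|A\|+\|A\|_{0,4}^2\big).
\end{equation}
Let $C_2$ be such that $\|A\|_{0,4}\le C_2\|A\|_Z$, and put
$$
M_1=1+C_1\big(3M+2+(C_2M+1)^2\big).
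$$
Let $\mathcal O$ be the set of fields $\exp A$ with $\|A\|_{0,6}+\|A\|_Z<M_1$. On $\mathcal O$ we have $\kappa\lesssim h^{1/2}M_1$. So for $h\le h_0$ the set $\mathcal O$ is open, \eqref{NG} holds on it, and $A$ is a smooth function of $U$. By \eqref{NG}, $\check U(0)\in\mathcal O$.

\paragraph{The equation for the gauge}
By \eqref{EA}, the condition $\dd_h^*\partial_tA+\mu\phi=0$ means that
\begin{equation}\label{ell}
\big(J(A)^{-1}D_U\phi,\dd\psi\big)+\mu(\phi,\psi)=-\big(J(A)^{-1}E,\dd\psi\big)\qquad\forall\psi\in V_h^0 .
\end{equation}
Write $J(A)^{-1}D_U\phi=\dd\phi+r$. Then $|r_e|\lesssim|A_e|(|\phi_x|+|\phi_y|)$, so on $\mathcal O$
$$
\|r\|\lesssim\|A\|_{0,6}\|\phi\|_{0,3}\lesssim M_1\|\phi\|^{1/2}\|\phi\|_1^{1/2}.
$$
Choose $\mu=1+cM_1^4$ with $c\ge c_0$ large. By Young's inequality, the left side of \eqref{ell} with $\psi=\phi$ is at least $\frac12\|\phi\|_1^2$. Thus \eqref{ell} has a unique solution $\phi=\Phi(U,E)$. It is smooth in $U\in\mathcal O$ and linear in $E$, and $\|\phi\|_1\lesssim\|E\|_U$.

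Define $g$ by the ordinary differential equation
$$
\partial_tg_x=-\Phi(g\cdot\check U,g\cdot\check E)_x\,g_x,\qquad g_x(0)=1 .
$$
Its solution exists as long as $U=g\cdot\check U$ stays in $\mathcal O$. The transformed path has $\phi=\Phi(U,E)$, so it satisfies the gauge condition. Since $\partial_tA=J(A)^{-1}E+\dd\phi+r$, it also satisfies the last inequality in \eqref{gbounds}.

\paragraph{Continuation}
As long as $U\in\mathcal O$, integration in time gives
$$
\|A(t)-A(0)\|\le C_M\ell,\qquad\|\dd_h^*(A(t)-A(0))\|\le\mu C_M\ell .
$$
Interpolating with the $L^6$ bound,
$$
\|A(t)-A(0)\|_{0,4}\le(C_M\ell)^{1/4}(2M_1)^{3/4}.
$$
Choose $\ell$ so that these three quantities are at most $1$. The norms $\|E\|_U$ and $\|B_U\|_U$ are gauge invariant, so \eqref{NG} yields $\|A\|_{0,6}+\|A\|_Z\le M_1-1$. Hence $U$ stays in a compact subset of $\mathcal O$, and $g$ exists on $[0,T]$. \qed

\section{Uniqueness in the fixed gauge}\label{sec:uniq}

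This section contains the proof of Lemma~\ref{lem:uniq}. We may assume $T\le1$, and we fix $s=19/20$. Constants may depend on $\mu$, on $\|\dv A^0\|_1$ and on the norms \eqref{class} of the two solutions. We identify $1$-forms with vector fields and sum over repeated indices.

\paragraph{Tools}
Let $P_N$, $N=1,2,4,\dots$, be smooth Littlewood--Paley projections. Let $\Lambda$ be the Fourier multiplier with symbol $\max(1,|\xi|)$, $\xi\in\mathbb Z^3$. We use three standard facts.

First, we have the product laws \cite[Chapter~2]{BCD}
\begin{equation}\label{prod}
\begin{aligned}
H^{s_1}\cdot H^{s_2}&\subset B^{s_1+s_2-3/2}_{2,1}\subset H^{s_1+s_2-3/2}&&\text{if }s_1,s_2<\tfrac32,\ s_1+s_2>0,\\
B^{3/2}_{2,1}\cdot H^{s_1}&\subset H^{s_1}&&\text{if }|s_1|<\tfrac32 .
\end{aligned}
\end{equation}
Note that $H^2\subset B^{3/2}_{2,1}$.

Second, we have the Strichartz estimates on a compact three dimensional manifold \cite{MSS}. For $q>2$ and $1/q+1/r=1/2$,
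\begin{equation}\label{stri}
\|e^{\pm it\Lambda}P_Nv\|_{L^q([0,1];L^r)}\lesssim N^{2/q}\|v\|,\qquad\|e^{\pm it\Lambda}P_Nv\|_{L^q([0,1];L^\infty)}\lesssim N^{3/2-1/q}\|v\| .
\end{equation}
The second estimate follows from the first by Bernstein's inequality.

Third, let $X_\pm^{s,b}$ be the space with norm $\|e^{\pm it\Lambda}v\|_{H^b(\mathbb R;H^s)}$, and let $X^{s,b}_\pm(I)$ be its restriction to an interval $I$. For $b>1/2$ we have $X_\pm^{s,b}\subset L^pH^s$ for $2\le p\le\infty$. For such $b$ the estimates \eqref{stri} transfer to $X_\pm^{0,b}$, and summation over unit time intervals gives
\begin{equation}\label{transfer}
\|P_Nv\|_{L^{20/9}L^\infty}\lesssim N^{21/20}\|v\|_{X^{0,b}_\pm},\qquad\|P_Nv\|_{L^4L^{10/3}}\lesssim N^{2/5}\|v\|_{X_\pm^{0,b}} .
\end{equation}
The second of these uses $q=5$ and H\"older's inequality in time. If $v(0)=0$ and $I=[0,\tau]$ with $\tau\le1$, then by \cite[Lemma~2.1]{GTV}
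\begin{equation}\label{lin}
\|v\|_{X_\pm^{s,3/4}(I)}\lesssim\tau^{1/20}\|(\partial_t\pm i\Lambda)v\|_{X_\pm^{s,-1/5}(I)} .
\end{equation}

\paragraph{Reduction to a wave system}
Let $\PP$ be the Leray projection, with $\PP=1$ on constants. Put $u=\PP A$ and $a=A-u$. By \eqref{gauge}, $\dv A(t)=\dv A^0+\mu\int_0^t\phi$, so $a\in L^\infty H^2$.

The Gauss law reads $\dv E=-[A_j,E_j]$. Taking the divergence of $E=\partial_tA-\nabla\phi-[A,\phi]$ gives
\begin{equation}\label{phi}
(\mu-\Delta)\phi-\dv[A,\phi]=-[A_j,E_j].
\end{equation}
By \eqref{prod}, both $\dv[A,\phi]$ and $[A_j,E_j]$ lie in $L^\infty B^{-1/2}_{2,1}$. Hence $\phi\in L^\infty B^{3/2}_{2,1}$.

The evolution equation is
\begin{equation}\label{Eeq}
\partial_tE=\Delta A-\nabla\dv A+2[A_j,\partial_jA]-[A_j,\nabla A_j]+[\dv A,A]+[A_j,[A_j,A]]-[\phi,E].
\end{equation}
Define
$$
\NN(u,v)=\PP\big(2[u_j,\partial_jv]-[u_j,\nabla v_j]\big).
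$$
Applying $\PP$ to the definition of $E$ and to \eqref{Eeq}, we get
$$
\partial_tu=\PP E+f_1,\qquad\partial_t\PP E=-\Lambda^2u+\NN(u,u)+f_2 .
$$
Here $f_1=\PP[A,\phi]$. The term $f_2$ is the sum of the mean of $u$ and the projections of terms of the types $a\nabla A$, $A\nabla a$, $A^3$ and $\phi E$. By \eqref{prod}, $f_1\in L^\infty H^1$ and $f_2\in L^\infty L^2$.

The complexified fields $u_\pm=\frac12(u\pm i\Lambda^{-1}\PP E)$ are divergence free and belong to $L^\infty H^1$. They satisfy $u=u_++u_-$ and
\begin{equation}\label{half}
(\partial_t\pm i\Lambda)u_\pm=\tfrac12f_1\pm\tfrac i2\Lambda^{-1}\big(\NN(u,u)+f_2\big).
\end{equation}

\paragraph{Regularity of weak solutions}
We claim that for every $\alpha>0$
\begin{equation}\label{boot}
\|P_N\NN(u,u)\|_{L^2L^2}\lesssim N^\alpha .
\end{equation}
For $\alpha=1/2$ this follows from $u\nabla u\in L^\infty L^{3/2}$ and Bernstein's inequality.

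Suppose that \eqref{boot} holds for some $\alpha\le1/2$. Divide $[0,T]$ into $\lceil N^\alpha\rceil$ equal intervals $I_j$. By \eqref{half}, \eqref{stri}, Duhamel's formula and $\|P_Nu_\pm(t)\|\lesssim N^{-1}$,
$$
\|P_Nu\|_{L^2(I_j;L^\infty)}\lesssim N^{1/2-1/q}\big(1+N^{-\alpha/2}\|P_N\NN(u,u)\|_{L^2(I_j;L^2)}\big).
$$
Squaring and summing over $j$ gives $\|P_Nu\|_{L^2L^\infty}\lesssim N^{1/2-1/q+\alpha/2}$. For $q$ close to $2$ this is $\lesssim N^\beta$, where $\beta=3\alpha/5$.

Let $r=2/\beta$. Interpolation with $\|P_Nu\|_{L^\infty L^2}\lesssim N^{-1}$ yields
$$
\|P_Nu\|_{L^2L^r}\lesssim N^{\beta(1-\beta)-\beta}=N^{-\beta^2}.
$$
So $u\in L^2L^r$, and $u\nabla u\in L^2L^\rho$ with $1/\rho=1/2+1/r$. Bernstein's inequality now gives \eqref{boot} with exponent $3/r=9\alpha/10$. Iteration proves the claim.

The right side of \eqref{half} therefore lies in $L^2H^s$, and
\begin{equation}\label{reg}
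u_\pm\in X_\pm^{s,1}([0,T])\subset X_\pm^{s,3/4}([0,T]).
\end{equation}

\paragraph{The null form estimate}
For divergence free $u,v$ and any choice of the three signs, we claim that
\begin{equation}\label{null}
\|\NN(u,v)\|_{X_\pm^{s-1,-1/5}}\lesssim\|u\|_{X_\pm^{s,3/4}}\|v\|_{X_\pm^{s,3/4}} .
\end{equation}
Pair $\NN(u,v)$ with $w$ in the dual space, which has indices $(1-s,1/5)$. Let $(\tau_i,\xi_i)$, $i=0,1,2$, be the space-time frequencies of $w,u,v$. They sum to zero. Put $\lambda_i=1+|\tau_i\pm\Lambda(\xi_i)|$, with the sign that belongs to each factor.

Suppose first that all $\xi_i\ne0$, and let $l_1\ge l_2\ge l_3$ be their lengths. Since $\hat u\perp\xi_1$,
$$
|\hat u\cdot\xi_2|\le|\hat u|\frac{|\xi_1\times\xi_2|}{|\xi_1|},\qquad|\PP(\xi_0)\xi_2|=\frac{|\xi_1\times\xi_2|}{|\xi_0|}.
$$
So the symbol of $\NN$ is $\lesssim|\xi_1\times\xi_2|/l_3$. Let $\omega=l_2+l_3-l_1$, so that $0\le\omega\le l_3$. Heron's formula gives $|\xi_1\times\xi_2|^2\lesssim l_1^2\,l_3\,\omega$. For every choice of signs,
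$$
\omega\le|\pm l_1\pm l_2\pm l_3|\le\lambda_0+\lambda_1+\lambda_2 .
$$
Let $N_i$ be the dyadic size of $\Lambda(\xi_i)$, and let $N_+$ and $N_-$ be the largest and smallest of these. The symbol is then bounded by
$$
Cl_1(\omega/l_3)^{1/2}\le Cl_1(\omega/l_3)^{1/5}\lesssim N_+N_-^{-1/5}(\lambda_0\lambda_1\lambda_2)^{1/5}.
$$
The final bound also holds if some $\xi_i=0$, because then $N_-\approx1$.

Replace the three Fourier transforms by their moduli and absorb the factors $\lambda_i^{1/5}$. The new functions satisfy $u,v\in X_\pm^{s,11/20}$ and $w\in L^2H^{1-s}$. It remains to sum
$$
N_+N_-^{-1/5}\,\|P_{N_0}(P_{N_1}u\,P_{N_2}v)\|_{L^2L^2}\,\|P_{N_0}w\|_{L^2L^2}.
$$
We bound each term by a coefficient times the norms of the three dyadic pieces in these spaces. There are two cases.

If $N_0\approx N_+$, place the factor of lower frequency in $L^{20/9}L^\infty$ and the other in $L^{20}L^2$. By \eqref{transfer} the coefficient is
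$$
N_+N_-^{-1/5}\cdot N_-^{21/20}\cdot N_-^{-s}N_+^{-s}N_+^{s-1}=N_-^{-1/10}.
$$
We sum over the two comparable high frequencies by the Cauchy--Schwarz inequality, and then over $N_-$.

If $N_0=N_-\ll N_+$, place both factors in $L^4L^{10/3}$ and use Bernstein's inequality from $L^{5/3}$ to $L^2$. The coefficient is
$$
N_+N_-^{-1/5}\cdot N_-^{3/10}N_+^{4/5}\cdot N_+^{-2s}N_-^{s-1}=N_+^{-1/10}N_-^{1/20},
$$
which is summable. This proves \eqref{null}. Taking extensions, the estimate also holds on every interval, with the same constant.

\paragraph{The difference of two solutions}
Mark the second solution by a prime and differences by a tilde, so that $\tilde A=A-A'$. On $I=[0,\tau]$ put
$$
y=\sup_I\big(\|\tilde A\|_s+\|\tilde E\|_{s-1}+\|\tilde a\|_2\big),\qquad Y=\sum_\pm\|\tilde u_\pm\|_{X_\pm^{s,3/4}(I)} .
$$
Both are finite, the second by \eqref{reg}. From \eqref{phi},
$$
(\mu-\Delta)\tilde\phi-\dv[A,\tilde\phi]=\dv[\tilde A,\phi']-[\tilde A_j,E_j]-[A_j',\tilde E_j].
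$$
By \eqref{prod}, the right side is $O(y)$ in $H^{s-3/2}\subset H^{-1}$. So \eqref{coerc} gives $\|\tilde\phi\|_1\lesssim y$. Then $\dv[A,\tilde\phi]$ is $O(y)$ in $H^{-1/2}$, and therefore
$$
\|\tilde\phi\|_{s+1/2}\lesssim y .
$$
We apply \eqref{prod} to each term of $\tilde f_1$ and $\tilde f_2$:
\begin{itemize}
\item $\tilde A\phi$ and $A\tilde\phi$ are $O(y)$ in $H^s$;
\item $\tilde\phi E$, $\phi\tilde E$ and $\tilde AA^2$ are $O(y)$ in $H^{s-1}$;
\item $\tilde a\nabla A$, $a\nabla\tilde A$, $\tilde A\nabla a$ and $A\nabla\tilde a$ are $O(y)$ in $H^{s-1}$.
\end{itemize}
Here a factor without a tilde may belong to either solution. Thus $\|\tilde f_1\|_s+\|\tilde f_2\|_{s-1}\lesssim y$. Now \eqref{half}, \eqref{lin}, \eqref{reg} and \eqref{null} give
\begin{equation}\label{Y}
Y\lesssim\tau^{1/20}(Y+y).
\end{equation}

It remains to bound $y$. The divergence free parts satisfy $\|\tilde u\|_s+\|\PP\tilde E\|_{s-1}\lesssim Y$. From $\dv\tilde A=\mu\int_0^t\tilde\phi$ we get $\|\tilde a\|_2\lesssim\tau y$. The Gauss law and \eqref{prod} give $\|(1-\PP)\tilde E\|_{s-1/2}\lesssim y$. By \eqref{Eeq} and \eqref{prod}, $\|\partial_t\tilde E\|_{s-2}\lesssim y$, so $\|\tilde E\|_{s-2}\lesssim\tau y$. Interpolating between the last two bounds,
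$$
\|(1-\PP)\tilde E\|_{s-1}\lesssim\tau^{1/3}y .
$$
Altogether $y\lesssim Y+\tau^{1/3}y$. With \eqref{Y} this forces $y=Y=0$ for small $\tau$, and then $\tilde\phi=0$ as well. The constants are uniform on $[0,T]$, so finitely many steps finish the proof. \qed

\section{Special cases and applications}\label{sec:appl}

\paragraph{The Kogut--Susskind equations.}
On a cubic grid of spacing $h$, let $m^K$ be the trapezoidal rule. Its matrices are diagonal, so the transports $W_{K\sigma}$ drop out and \eqref{scheme} becomes
$$
L=\frac h2\sum_e|E_e|^2-\frac1h\sum_f\operatorname{Re}\tr(1-U_f).
$$
The equations of motion are
$$
\partial_tU_e=E_eU_e,\qquad h^2\,\partial_tE_e=-\sum_{f\supset e}\pi_{\g}(U_{f,e}).
$$
Here $U_{f,e}$ is the product around $f$ that begins with $U_e$, and $\pi_\g$ is the orthogonal projection onto $\g$. Theorem~\ref{thm:conv} shows that the continuum limit of classical Hamiltonian lattice gauge theory is the Yang--Mills flow, on the whole energy space and for all time.

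\paragraph{Whitney forms on tetrahedra.}
With $m^K$ the $L^2(K)$ product, \eqref{scheme} is a Hamiltonian variant of the simplicial gauge theory of \cite{CH}. For $G=U(1)$ the transports again drop out, and its linearization is the lowest order edge element method for the Maxwell equations. Theorem~\ref{thm:conv} applies to every shape regular, quasi-uniform sequence of meshes. If the discrete Gauss law holds initially, the scheme preserves it exactly.

\paragraph{The energy density.}
Let $\epsilon_h$ be the piecewise constant function whose integral over $K$ is the contribution of $K$ to $\EE_h$. It is gauge invariant, so it can be computed without fixing a gauge. Under the hypotheses of Theorem~\ref{thm:conv},
$$
\sup_{|t|\le T_0}\Big\|\epsilon_h(t)-\tfrac12\big(|E(t)|^2+|B(t)|^2\big)\Big\|_{0,1}\longrightarrow0 .
$$
Indeed, let $t_h\to t$ and use gauges in which the states converge. The transports then tend to the identity. The fields $E_h(t_h)$ and $B_h(t_h)$ differ by $o(1)$ in $L^2$ from the cellwise means of $E(t)$ and $B(t)$, on which $m^K$ is exact. In particular, on a bounded time interval no fixed fraction of the energy passes into oscillations at the scale of the mesh.

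\section{Conclusion}\label{sec:concl}

In the gauge \eqref{gauge}, the generalized Gaffney inequality and the discrete compactness of \cite{HHX} extend to nonabelian lattice fields. Together with the uniqueness of weak solutions, they give convergence to the Yang--Mills flow for arbitrary data of finite energy.

The mesh enters only through Lemmas~\ref{lem:HHX}--\ref{lem:cov}, and all dispersive estimates are applied to the limit. The same division of the proof may be useful for higher order schemes and for theories with matter fields. We have not treated these, nor time discretization, nor convergence rates for smoother data. Domains with boundary would require a substitute for the estimates of Section~\ref{sec:uniq}.

\end{document}
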